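\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fD}{\mathfrak D}
\newcommand{\one}{\mathbf e}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Kaw}{Kaw}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ev}{ev}

\title{Quantum Elliptic Cohomology and the Fay Identity}
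\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a splitting theorem for virtual orbifold elliptic genera of spaces of stable maps, twisted at the nodes by Kronecker's function. With it we construct a quantum elliptic cohomology ring for every smooth projective variety, over the whole moduli stack of complex elliptic curves. The product is defined by three-point invariants and the classical pairing alone. Its structure constants are modular and have integral $q$-expansions, and it governs the elliptic genera of spaces of maps from fixed curves of all genera. For projective space, the defining relation of the ring is the elliptic Bethe equation.
\end{abstract}

\section{Introduction}

The two-variable elliptic genus of a compact complex manifold $M$ with Chern roots $x_i$ is
\[
\int_M\prod_i x_i\,\frac{\sigma(x_i+p)}{\sigma(x_i)\,\sigma(p)},
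\]
where $\sigma$ is the Weierstrass function of a lattice $\Lambda\subset\C$. Rationally, it is the quotient of complex cobordism by classical flops \cite{Tot}. It is modular, since it depends only on $\Lambda$ and $p$. It is also integral, since its $q$-expansion consists of holomorphic Euler characteristics, beginning with the $\chi_{-y}$-genus.

On an orbifold these two properties come apart. The integral above is still modular, but it has denominators. Applied to spaces of stable maps, it gives a specialization of the ``fake'' quantum cobordism of Coates and Givental \cite{CG}. The multiplicative theory of Huq-Kuruvilla \cite{HK} uses true Euler characteristics, and so removes the denominators. But Kawasaki's formula for these is a sum over single automorphisms, which favors one generator of $\Lambda$ over the other. To keep both properties one sums over commuting pairs of automorphisms, as in the orbifold elliptic genus of Borisov and Libgober \cite{BL} (see \cite{DLM} for orbifolds that are not global quotients). Our aim is to build a quantum product from this genus.

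The difficulty is associativity. The fiber of a space of stable maps over a boundary point of $\overline{M}_{0,4}$ has many components, and outside ordinary cohomology its class is not the sum of theirs. In $K$-theory, Givental and Lee \cite{Gi2,Lee} correct for the overlaps by deforming the pairing. For Morava-local theories, Abouzaid, McLean and Smith \cite{AMS} correct the fundamental class using the formal group law. Bouaziz, Huq-Kuruvilla and Lee \cite{BHL} have recently treated a general class of theories by summing over chains of rational curves and then lifting an idempotent. The elliptic examples in these works are local at a supersingular curve. A quantum elliptic cohomology over a global base, such as the moduli stack of elliptic curves, is named in \cite{BHL} as a goal for later work, and it is also sought in physics \cite{CSZ}. The integral cobordism classes of Abouzaid and Bai \cite{AB} can be mapped to any genus, but no product is constructed there.

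We use a twisting at the nodes, similar to the twistings of type III in \cite{HK}. The parameter $p$ is allowed to change from node to node, linearly in the degree of the curve that the node cuts off. The contributions of the overlaps then cancel, by Fay's trisecant identity. For every smooth projective $X$ we obtain:
\begin{itemize}
\item splitting and genus reduction formulas for a fixed domain curve, with the classical pairing and no correction terms (Theorem \ref{split});
\item an associative quantum product (Theorem \ref{ring}), which is modular for the full group $SL_2(\Z)$ (Theorem \ref{modular}) and integral at the cusp (Theorem \ref{integral});
\item a formula of Verlinde type for the elliptic genera of spaces of maps from a curve of any genus, including the untwisted genera (Theorem \ref{tqft}).
\end{itemize}
For projective space we compute the ring, and find the one-particle elliptic Bethe equation that Nekrasov and Shatashvili \cite{NS} derived from four-dimensional gauge theory. The trigonometric version of the construction gives a product on the Hirzebruch $K$-theory of \cite{HK}, with the Givental--Lee product as a limit.

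We work with the complex-analytic model of elliptic cohomology and with its expansion at the Tate curve. We do not construct a theory at the level of spectra, and we do not integrate over the moduli of the domain.

\begin{rem}
The parameter $p$ is that of the Jacobi orientation \cite{AFG}. Attaching different parameters to the components of a divisor is the idea behind the elliptic class of a pair \cite{BL}. Rim\'anyi and Weber \cite{RW} used such parameters, together with the Fay identity, in elliptic Schubert calculus, where they match the K\"ahler parameters of \cite{AO}. That the Fay identity is an associativity constraint was shown by Polishchuk \cite{Po}.
\end{rem}

\section{Elliptic invariants of stable maps}

Spaces of maps carry their derived structure \cite{STV}, and fiber products are derived. We use the virtual classes of quasi-smooth stacks, and their compatibility with base change and proper pushforward \cite{Kh}. Cohomology has complex coefficients and is completed by degree. Koszul signs are understood.

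\subsection{The Kronecker function}

Fix a lattice $\Lambda\subset\C$. A \emph{weight} is an element $a\in\Hom(\Lambda,\C)$, extended linearly to $\Lambda\otimes\Q$. Let $\iota$ be the inclusion of $\Lambda$ in $\C$, and let $\eta$ be the quasi-period map of the Weierstrass $\zeta$-function. By Legendre's relation, every weight is uniquely of the form $a=c\iota+p\eta$. We call $a$ \emph{generic} if $p\notin\Lambda\otimes\Q$, and then put
\[
\varphi_a(x)=e^{cx}\frac{\sigma(x+p)}{\sigma(x)\sigma(p)}.
\]
This is the unique meromorphic function that satisfies $\varphi_a(x+\omega)=e^{a(\omega)}\varphi_a(x)$ for $\omega\in\Lambda$, has only simple poles on $\Lambda$, and has residue $1$ at $0$. It does not vanish at torsion points. For $t\in\Lambda\otimes\Q$ define the Laurent series
\[
\Phi_a(t;x)=e^{-a(t)}\varphi_a(t+x).
\]
It depends only on $t$ modulo $\Lambda$. Its polar part is $\delta_t/x$, where $\delta_t=1$ if $t\in\Lambda$ and $\delta_t=0$ otherwise. Note also that
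\begin{equation}\label{shift}
\Phi_{a+c\iota}(t;x)=e^{cx}\Phi_a(t;x).
\end{equation}

\subsection{Elliptic classes of stacks}

Let $M$ be a proper quasi-smooth Deligne--Mumford stack, and let $N$ be a multiple of the orders of its stabilizers. Put $\Gamma=\Hom(\Lambda,\Z/N)$, and identify the characters of $\Gamma$ with the $N$-torsion points of $\C/\Lambda$. The double inertia stack
\[
IM=\Map(B\Gamma,M)
\]
classifies points of $M$ with two commuting automorphisms. Its tangent complex is the $\Gamma$-invariant part of $T_M$ \cite{HLP}. It is proper, quasi-smooth and independent of $N$. The functor $I$ preserves fiber products and does not change schemes.

A vector bundle $V$ on $M$ splits over $IM$ into eigenbundles $V_t$. For a generic weight $a$, set
\[
\Ell_a(V)=\prod_{x\text{ root of }V_0}x\,\Phi_a(0;x)\ \prod_{t\ne0}\ \prod_{x\text{ root of }V_t}\Phi_a(t;x)\ \in\ H^*(IM).
\]
This class is multiplicative and invertible, and $\Ell_a(\OO)=1$. It extends to perfect complexes through their Chern characters.

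\subsection{Correlators}

Let $X$ be a smooth projective variety, and $C$ a smooth stable curve of genus $g$ with $n$ marked points. Let $M(C,\beta)$ be the fiber over $C$ of the stabilization map $\overline M_{g,n}(X,\beta)\to\overline M_{g,n}$. Its virtual dimension is $(1-g)\dim X+c_1(X)\cdot\beta$. It maps to the smooth Artin stack $\fM(C,\beta)$ of domain curves, whose components are labelled by their degrees as in \cite{Co}.

Such a domain consists of $C$ with rational trees attached. Each node cuts off from $C$ a tree containing at most one marking, and by stability this tree has degree $\gamma\neq0$. We say that the node has \emph{type} $(i,\gamma)$ if the tree contains the $i$th marking, and type $(0,\gamma)$ if it contains none.

Let $b:\fD_{i,\gamma}\to\fM(C,\beta)$ be the stack of curves with a chosen node of type $(i,\gamma)$. The map $b$ is finite and unramified, and its normal bundle $L$ is the smoothing line of the node. Put $R_{i,\gamma}=b_*L$. This is a perfect complex, locally the sum of the complexes $[\OO\to\OO(D)]$ over the branches $D$ of the given type. For $i\ge1$, stability allows at most one node of each type. In that case $\fD_{i,\gamma}$ is a smooth divisor, and $R_{i,\gamma}=\OO(\fD_{i,\gamma})-\OO$ in $K$-theory.

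A \emph{color} is any function $\alpha$ from nonzero effective curve classes to generic weights. We fix a generic weight $z$, and a color $\alpha_0=\nu$ for the unmarked trees. The simplest choice is the constant function $\nu=z$. Given colors $\alpha_1,\dots,\alpha_n$, write $M=M(C,\beta)$ and
\begin{equation}\label{theta}
\Theta=\Ell_z\Big(T_M-\sum_{i,\gamma}R_{i,\gamma}\Big)\prod_{i,\gamma}\Ell_{\alpha_i(\gamma)}(R_{i,\gamma}).
\end{equation}
Let $H=H^*(X)[[Q]]$, where $Q$ denotes the Novikov variables. We write $u^\alpha$ for a class $u\in H$ equipped with the color $\alpha$. The \emph{elliptic correlators} are
\[
\langle u_1^{\alpha_1},\dots,u_n^{\alpha_n}\rangle_g=\sum_\beta Q^\beta\int_{[IM(C,\beta)]^{\vir}}\Theta\,\prod_{i=1}^n\ev_i^*u_i .
\]
All the ingredients are defined in families. So the correlators are deformation invariants of $X$, are independent of $C$, and are symmetric in the colored inputs. If every color is constant and equal to $z$, then $\Theta=\Ell_z(T_M)$, and we have the untwisted virtual orbifold elliptic genus.

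\section{The splitting theorem}

Let $\lambda:H_2(X;\Z)\to\Hom(\Lambda,\C)$ be a homomorphism with generic values on nonzero effective classes. For example, one can take $\lambda(\gamma)=(\deg\gamma)\,z$, where the degree is measured by an ample class. Then $\lambda$ and $-\lambda$ are colors. Equip $H$ with the classical pairing
\[
(u,v)=\int_X u\,v\,\Ell_z(TX),
\]
and let $\sum_k v_k\otimes v_k'$ be the inverse tensor.

\begin{thm}\label{split}
Let $\mathbf u$ and $\mathbf u'$ be lists of inputs with arbitrary colors. Whenever the curves involved are stable,
\begin{align*}
\langle\mathbf u,\mathbf u'\rangle_{g+g'}&=\sum_k\langle\mathbf u,(v_k)^{-\lambda}\rangle_{g}\,\langle (v_k')^{\lambda},\mathbf u'\rangle_{g'},\\
\langle\mathbf u\rangle_{g+1}&=\sum_k\langle\mathbf u,(v_k)^{-\lambda},(v_k')^{\lambda}\rangle_{g}.
\end{align*}
\end{thm}

We prove this in Section 7. The proof rests on the following identity, which for $r=2$ is Fay's.

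\begin{lem}\label{fay}
Let $r\ge1$, and let $a_0,\dots,a_r$ be weights with generic differences. If $t_0+\dots+t_r\in\Lambda$, then
\[
\sum_{j=0}^r\ \prod_{k\ne j}\Phi_{a_k-a_j}(t_k;x_k)
\]
vanishes on the hyperplane $x_0+\dots+x_r=0$.
\end{lem}

\begin{proof}
We may assume $\sum t_k=0$. Put $u_k=t_k+x_k$, so that $\sum u_k=0$, and write $a_k=c_k\iota+p_k\eta$. The exponential factor of the $j$th term is $\exp\sum_k(c_ku_k-a_k(t_k))$, which does not depend on $j$. After it is removed, the $j$th term is minus the residue at $s=p_j$ of
\[
\prod_{k=0}^r\frac{\sigma(u_k+p_k-s)}{\sigma(u_k)\,\sigma(p_k-s)}.
\]
This function of $s$ is elliptic because $\sum u_k=0$, and it has no other poles. So the residues sum to zero.
\end{proof}

\section{Quantum elliptic cohomology}

\subsection{The product}

Define a product on $H$ by
\[
(u\star v,w)=\langle u^\lambda,v^\lambda,w^{-\lambda}\rangle_0 .
\]

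\begin{thm}\label{ring}
The product $\star$ is associative and graded commutative. It reduces to the cup product modulo $Q$, and it has a unit $\one$ congruent to $1$ modulo $Q$.
\end{thm}

\begin{proof}
For inputs $u,v$ of any colors, define $[u,v]\in H$ by $([u,v],w)=\langle u,v,w^{-\lambda}\rangle_0$, and give it the color $\lambda$. This operation is commutative, and on inputs of color $\lambda$ it is $\star$. Theorem \ref{split} gives
\begin{equation}\label{merge}
\langle u,v,w,w'\rangle_0=\langle[u,v],w,w'\rangle_0 .
\end{equation}
Taking $w'$ of color $-\lambda$, we see that $[[u,v],w]$ is symmetric in $u,v,w$. This proves associativity.

In degree zero the three-pointed space is $X$, which gives the cup product. Hence $u\mapsto 1\star u$ is bijective. Let $\one$ be the solution of $1\star\one=1$. Every element has the form $u\star1$, so $\one$ is a unit.
\end{proof}

We call $(H,\star)$ the \emph{quantum elliptic cohomology} of $X$. By Corollary \ref{indep} below, its isomorphism class does not depend on $\lambda$.

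\subsection{Modularity}

For $\tau$ in the upper half-plane, take $\Lambda=2\pi i(\Z\tau+\Z)$, and record each weight $a$ by the column vector with entries $a(2\pi i\tau)$ and $a(2\pi i)$. Fix homogeneous inputs $u_i\in H^*(X)$. The coefficient of $Q^\beta$ in a correlator is then a function $f(\tau,\mathbf a)$, where $\mathbf a$ lists the finitely many weights in \eqref{theta}.

\begin{thm}\label{modular}
The function $f$ is meromorphic, and is holomorphic wherever each weight $c\iota+p\eta$ has $Np\notin\Lambda$. It is periodic in each weight with respect to $2\pi iN\Z^2$. For $S=\left(\begin{smallmatrix}*&*\\ m&m'\end{smallmatrix}\right)\in SL_2(\Z)$,
\[
f(S\tau,S\mathbf a)=(m\tau+m')^{k}f(\tau,\mathbf a),\qquad k=(1-g)\dim X+c_1(X)\cdot\beta-\tfrac12\sum_i\deg u_i .
\]
\end{thm}

\begin{proof}
The function $f$ is a polynomial in the coefficients of the series $\Phi_a(t;x)$ with $Nt\in\Lambda$, and in the inverses of their leading coefficients. This gives the first assertion. Periodicity holds because $\varphi_a$ depends only on the character $e^a$ of $\Lambda$, and $e^{-a(t)}$ has the stated periods.

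Now rescale $\Lambda$ by $\kappa\in\C^*$, and transport the weights and torsion points. The series $\Phi_a(t;x)$ becomes $\kappa^{-1}\Phi_a(t;x/\kappa)$. Consider a component of $IM$ on which the fixed and moving parts of $T_M$ have ranks $d_0$ and $d_1$. The part of $\Theta$ in $H^{2j}$ is multiplied by $\kappa^{-j-d_1}$, and only $j=d_0-\frac12\sum\deg u_i$ contributes to the integral. So $f$ is multiplied by $\kappa^{-k}$. The definition of $f$ uses no basis of $\Lambda$, so the transformation law is the case $\kappa=(m\tau+m')^{-1}$.
\end{proof}

\subsection{Integrality}

Put $q=e^{2\pi i\tau}$, and suppose that all weights vanish on $2\pi i$. Write $y_a^s=e^{-s\,a(2\pi i\tau)}$ for $s\in\Q$. We expand in $q$ with these numbers held fixed. Let
\[
\mathcal R=\Z\big[\,y_a^{s},\ (1-y_a^m)^{-1}\ :\ s\in\Q,\ m\ge1\,\big],
\]
where $a$ runs over the weights in use. If these are integer multiples of $z$ and $y_z$ is transcendental, for example, then no prime is invertible in $\mathcal R$.

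\begin{thm}\label{integral}
If the inputs are Chern characters of classes in the topological $K$-theory $K^*(X)$, then the correlators lie in $\mathcal R[[q]][[Q]]$. The span of $\ch K^*(X)$ over $\mathcal R[[q]][[Q]]$ is closed under $\star$ and contains $\one$.
\end{thm}

We use the virtual Kawasaki--Riemann--Roch theorem \cite{Ton} in its relative form \cite{Toe,RS}. Let $M'$ be a proper quasi-smooth Deligne--Mumford stack whose truncation is a quotient stack with projective coarse space. Let $I_1M'$ be its ordinary inertia stack, with universal automorphism $h$. For a morphism $F$ from $M'$ to a smooth projective variety $Y$, and for $W\in K^0(M')$,
\begin{equation}\label{krr}
\ch F_*(W\otimes\OO^{\vir})\,\td(TY)=F_*\big(\ch\tr_h(W)\,\Kaw(T_{M'})\cap[I_1M']^{\vir}\big).
\end{equation}
Here $\Kaw(V)=\td(V^h)/\ch\tr_h\wedge_{-1}(V/V^h)^*$.

\begin{proof}[Proof of Theorem \ref{integral}]
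Let $M=M(C,\beta)$ and $M'=I_1M$, with universal automorphism $h'$. Then $IM=I_1M'$. On the eigenbundle indexed by $t=2\pi i(r+s\tau)$, with $0\le s<1$, the automorphisms $h$ and $h'$ act by $e^{2\pi ir}$ and $e^{2\pi is}$. Put
\[
\vartheta(Z)=(1-Z^{-1})\prod_{m\ge1}\frac{(1-q^mZ)(1-q^mZ^{-1})}{(1-q^m)^2}.
\]
The characterization of $\varphi_a$ gives $\varphi_a(x)=\vartheta(ye^x)/(\vartheta(e^x)\vartheta(y))$, where $y=y_a$. With $Z=e^{2\pi ir+x}$ we get
\begin{equation}\label{product}
\Phi_a(t;x)=\frac{y^{s-\lceil s\rceil}}{\vartheta(y)}\prod_{\substack{m>0\\ m\in s+\Z}}\frac{1-q^myZ}{1-q^mZ}\ \prod_{\substack{m\ge0\\ m\in-s+\Z}}\frac{1-q^my^{-1}Z^{-1}}{1-q^mZ^{-1}} .
\end{equation}

Let $V$ be a vector bundle on $M$. In $\Ell_a(V)$, the denominators with $m=0$ combine with the factors $x$ to give $\Kaw(V^{h'})$. The remaining factors are scalars, or characters of exterior and symmetric powers of the $h'$-eigenbundles of $V$ and their duals. These eigenbundles are defined on $M'$. So if $\mathcal K\subset H^*(IM)$ denotes the $\mathcal R$-span of $\ch\tr_hK^0(M')$, then
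\[
\Ell_a(V)/\Kaw(V^{h'})\in\mathcal K[[q^{1/N}]].
\]
This series is invertible in $\mathcal K[[q^{1/N}]]$. Indeed, its constant term is a unit times $\prod(1-y^{-1}Z^{-1})$, taken over the roots of $V^{h'}$. That product divides $\prod(1-y^{-N}Z^{-N})$ in $\mathcal K$, and the latter is a power of $1-y^{-N}$ plus a nilpotent element. The same conclusions therefore hold for virtual bundles $V$.

The arguments of $\Ell$ in \eqref{theta} add up to $T_M$, and $T_M^{h'}=T_{M'}$. Hence $\Theta\in\Kaw(T_{M'})\,\mathcal K[[q^{1/N}]]$. Applying \eqref{krr} to $\ev:M'\to X^n$ gives
\[
\ev_*(\Theta\cap[IM]^{\vir})=\td(TX^n)\,\ch(W_\beta),\qquad W_\beta\in (K^0(X^n)\otimes\mathcal R)[[q^{1/N}]].
\]
The left side is invariant under $\tau\mapsto\tau+1$, so it involves only integer powers of $q$. The first claim now follows from the topological Riemann--Roch theorem on $X^n$.

Likewise $\Ell_z(TX)=\td(TX)\ch(W_X)$ for a unit $W_X$. If $\pi_3:X^3\to X$ is the last projection, then
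\[
\ch u\star\ch v=\sum_\beta Q^\beta\ch\Big(W_X^{-1}\,\pi_{3*}\big(W_\beta\cdot(u\boxtimes v\boxtimes 1)\big)\Big).
\]
So the span is closed under $\star$. The operator $u\mapsto1\star u$ is the identity modulo $Q$, so it is bijective on the span. Hence the span contains $\one$.
\end{proof}

\section{Formula for the correlators}

Give $\one$ the color $\lambda$. For each color $\alpha$ define an operator $G_\alpha$ on $H$, and define a functional $\varepsilon$, by
\[
G_\alpha u=[u^\alpha,\one],\qquad \varepsilon(u)=\langle u^\lambda,\one,\one\rangle_0 .
\]
Each $G_\alpha$ is the identity modulo $Q$, and $G_\lambda$ is the identity.

\begin{thm}\label{tqft}
The form $\varepsilon(u\star v)$ is nondegenerate. Let $\mathbf w\in H$ be the image of its inverse tensor under $\star$. For every stable pair $(g,n)\ne(0,3)$ and all colors,
\[
\langle u_1^{\alpha_1},\dots,u_n^{\alpha_n}\rangle_g=\varepsilon\big(G_{\alpha_1}u_1\star\dots\star G_{\alpha_n}u_n\star\mathbf w^{\star g}\big).
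\]
In particular, for $\nu=z$ and $g\ge2$, the generating series of the virtual orbifold elliptic genera of the spaces $M(C,\beta)$ is $\varepsilon(\mathbf w^{\star g})$.
\end{thm}

\begin{proof}
We write $Gu$ when the color of $u$ is understood. The symmetry of $[[u,v],w]$ gives
\[
[u,v]=[[u,v],\one]=[[u,\one],v]=[Gu,v].
\]
Applying this twice, we get $[u,v]=Gu\star Gv$. If $u,v$ have color $\lambda$, then \eqref{merge} gives $\langle u,v,\one\rangle_0=\langle u,v,\one,\one\rangle_0=\varepsilon(u\star v)$. If $u$ has color $\lambda$ and $v,w$ are arbitrary, it follows that
\[
\langle u,v,w\rangle_0=\langle u,\one,v,w\rangle_0=\langle u,\one,[v,w]\rangle_0=\varepsilon(u\star Gv\star Gw).
\]
In particular $(u,w)=\varepsilon(u\star G_{-\lambda}w)$. So the form is nondegenerate, and its inverse tensor is $\sum_kG_{-\lambda}v_k\otimes v'_k$. For arbitrary $u,v$ we also get
\[
\langle u,v,w^{-\lambda}\rangle_0=([u,v],w)=\varepsilon(Gu\star Gv\star G_{-\lambda}w).
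\]

Thus the formula holds for three-point correlators of genus zero in which some input has color $\pm\lambda$. If $(g,n)\neq(0,3)$, repeated use of Theorem \ref{split} expresses any correlator as a contraction of these along a trivalent graph of genus $g$. Each edge carries the inverse tensor of the Frobenius algebra $(H,\star,\varepsilon)$. In any commutative Frobenius algebra, such a contraction equals the stated expression.
\end{proof}

\begin{cor}\label{indep}
The rings defined by two homomorphisms $\lambda$ and $\lambda'$ are isomorphic.
\end{cor}

\begin{proof}
Let $\star'$ and $\one'$ be the product and unit for $\lambda'$, and put $G=G_{\lambda'}$. By \eqref{merge} for $\lambda'$ and Theorem \ref{tqft} for $\lambda$,
\[
(u\star'v\star'w,w')=\varepsilon(Gu\star Gv\star Gw\star G_{-\lambda'}w').
\]
The left side is the same for the triples $(u,v,\one')$ and $(u\star'v,\one',\one')$. The element $G\one'$ is invertible, so $Gu\star Gv=G(u\star'v)\star G\one'$. Hence $u\mapsto Gu\star(G\one')^{-1}$ is an isomorphism.
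\end{proof}

\section{Specialization and examples}

\subsection{Hirzebruch $K$-theory}

Replace $\Lambda$ by $2\pi i\Z$, so that $IM$ becomes the ordinary inertia stack. Take as generic weights the elements $y\in\C^*$ of infinite order, with the group law written multiplicatively, and put
\[
\Phi_y(t;x)=\frac{1-y^{-1}Z^{-1}}{(1-y^{-1})(1-Z^{-1})},\qquad Z=e^{t+x}.
\]
This is \eqref{product} with $s=0$ and $q=0$, so Lemma \ref{fay} still holds. The proofs of Theorems \ref{split}, \ref{ring} and \ref{tqft} then apply unchanged. By \eqref{krr}, the correlators are true Euler characteristics. Up to normalization, they are the invariants of the Hirzebruch $K$-theory of \cite{HK} with parameter $y_z^{-1}$, twisted at the nodes.

Now let the weights $z$, $\nu(\gamma)$ and $\lambda(\gamma)$ tend to infinity. The function $\Phi_y$ tends to $1/(1-Z^{-1})$ as $y\to\infty$, and to $Z^{-1}/(1-Z^{-1})$ as $y\to0$. So the product is defined in the limit by the class
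\[
\OO^{\vir}\otimes\OO\Big(-\sum_\gamma\fD_{3,\gamma}\Big)=\OO^{\vir}\otimes\prod_\gamma(1-\OO_{\fD_{3,\gamma}}).
\]
Expanding it gives the alternating sum over chains that inverts the quantum pairing of \cite{Gi2,Lee}. The limit is therefore small quantum $K$-theory.

\subsection{Example: projective space}

We return to the elliptic theory. For projective space, a suitable color $\nu$ gives the ring in closed form.

\begin{thm}\label{bethe}
Let $X=\PP^{\ell-1}$ with $\ell\ge2$, and let $\nu(m)=\big(\ell m(m+1)/2-1\big)z$. Then
\[
(H,\star)\cong\C[[\xi,Q]]\big/\big(\varphi_z(\xi)^{-\ell}-Q\big),
\]
where $\xi$ is congruent to the hyperplane class modulo $Q$.
\end{thm}

For $z=p\eta$ the relation reads $\sigma(\xi)^\ell\sigma(p)^\ell=Q\,\sigma(\xi+p)^\ell$. This is the Bethe equation mentioned in the introduction.

We need the McKay correspondence of \cite{BL} for stacks that are not quotients by finite groups. Let $M$ be a smooth proper Deligne--Mumford stack with projective coarse space, and $\Delta\subset M$ a normal crossings divisor. Let $F:M\to Y$ be a birational morphism to a smooth projective variety, which is an open immersion outside $\Delta$. For each component $D$ of $\Delta$, define $R_D$ from the normalization of $D$ as in Section 2.3, and let $\ld(D)=1+\operatorname{ord}_D(K_M-F^*K_Y)$.

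\begin{lem}\label{mckay}
Let $\Theta=\Ell_z(T_M-\sum R_D)\prod\Ell_{\ld(D)z}(R_D)$. Then $F_*(\Theta\cap[IM])=\Ell_z(TY)\cap[Y]$.
\end{lem}

\begin{proof}
If $M$ is a variety and $\Delta$ has smooth components, this is the change of variables formula of \cite[Section 3]{BL}. That formula is stated for $z(2\pi i)=0$. The general case follows from \eqref{shift}, since adding $c\iota$ to $z$ multiplies both sides by $e^{c\,c_1(Y)}$.

In general, blowing up strata makes the components of $\Delta$ smooth. By the destackification theorem \cite{BR}, a further sequence of modifications turns $M$ into an iterated root stack over a smooth projective variety, along a simple normal crossings divisor. Each modification is either a blow-up of a smooth center having normal crossings with $\Delta$, or a root along a component of $\Delta$. Exceptional divisors are added to $\Delta$. So it suffices to check that $\Theta$ pushes forward to $\Theta$ under these two operations.

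\emph{Blow-ups.} Let $\pi$ be the blow-up of $Z$, and let $j$ be the inclusion of the exceptional divisor $E$. Write the normal bundle of $Z$ in $K$-theory as $\sum_a\mathcal N_a$. Here the normal line of a branch $D\supset Z$ has weight $a=\ld(D)z$, and the remaining directions have weight $z$. Then $E$ has weight $b=\sum_a(\rk\mathcal N_a)\,a$. The tangent class changes by $\OO(E)-\OO-\sum_a j_*\pi^*\mathcal N_a$. The class $R_D$ changes by minus $j_*\pi^*$ of the normal lines of those branches of $D$ that contain $Z$. So the new class is $\pi^*\Theta\cdot\Xi$, where
\[
\Xi=\Ell_b(\OO(E))\prod_a\Ell_a(j_*\pi^*\mathcal N_a)^{-1}.
\]

The new double inertia stack consists of the blow-up of $IM$ along $IZ$, together with the projectivizations of the nontrivial normal eigenbundles over $IZ$. By Riemann--Roch for $j$ and the projective bundle formula, $\pi_*\Xi-1$ is the pushforward from $IZ$ of a universal series in the Chern classes of the eigenbundles of the $\mathcal N_a$. To see that this series vanishes, it suffices to treat the origin in a sum of lines, equivariantly for the torus that scales them, because pushforward from the origin is then injective.

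Let the lines have weights $a_k$, characters $t_k$ and Chern classes $x_k$. By localization, the required identity is
\[
\sum_i\Phi_b(t_i;x_i)\prod_{k\ne i}\Phi_{a_k}(t_k-t_i;x_k-x_i)=\prod_k\Phi_{a_k}(t_k;x_k).
\]
Every term has the factor $e^{-\sum a_k(t_k)}$. What remains is the residue theorem for the function $\varphi_b(s)\prod_k\varphi_{a_k}(t_k+x_k-s)$ of $s$, which is elliptic since $b=\sum a_k$.

\emph{Roots.} Taking an $m$th root along a divisor $D$ of weight $a$ gives a divisor of weight $ma$, and leaves $T_M-\OO(D)$ unchanged. Consider a component of $IM$ on which $\OO(D)$ has character $t$ and Chern class $x$. Its preimage has one piece for each $t'$ with $mt'=t$ in $\C/\Lambda$. For $t'=0$ the piece is a root stack, of degree one. Every other piece is a $\mu_m$-gerbe over the part of the component that lies in $D$, of degree $1/m$. So the required identity is
\[
\frac1m\sum_{mt'=t}\Phi_{ma}(t';x/m)=\Phi_a(t;x).
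\]
It holds because $\frac1m\sum_{\omega\in\Lambda/m\Lambda}e^{-a(\omega)}\varphi_{ma}\big((u+\omega)/m\big)$ has the properties that characterize $\varphi_a(u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bethe}]
Let $C$ be $\PP^1$ with four marked points. Since $X$ is convex, $M=M(C,d)$ is smooth and its boundary has normal crossings. There is a birational morphism $F$ from $M$ to the space $Y=\PP^{\ell(d+1)-1}$ of $\ell$-tuples of polynomials of degree at most $d$ \cite{Gi1}. It is an open immersion outside the boundary.

We compute the numbers $\ld(D)$. Choose a coordinate $x$ centered at the $i$th marking, and write a point of $Y$ as $\sum f_jx^j$ with $f_j\in\C^\ell$. Substitute $f_j=s^{m-j}f_j'$ for $j\le m$. As $s\to0$, the map acquires the bubble $\sum_{j\le m}f'_j\,(x/s)^j$, attached by a node with smoothing parameter $s$. Thus the divisor $D_{i,m}$ of type $(i,m)$ agrees at its generic point with the exceptional divisor of the weighted blow-up of $Y$ with weights $m-j$. Summing the weights gives
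\[
\ld(D_{i,m})=\ell m(m+1)/2 .
\]
Moreover $f_0$ vanishes to order $m$ along $D_{i,m}$. So if $P$ and $P_Y$ are the hyperplane classes of $X$ and $Y$, then
\begin{equation}\label{hyper}
F^*P_Y=\ev_i^*P+\sum_m m\,D_{i,m}.
\end{equation}

For an unmarked tree, let the center of the coordinate vary in $C$. The same computation over $Y\times C$ gives the value $\ell m(m+1)/2$ for the divisor swept out by the bubbles in the universal curve. This divisor has multiplicity one in the pullback of $D_{0,m}$, and also in the relative canonical divisor of the universal curve over $M\times C$. Hence $\ld(D_{0,m})=\ell m(m+1)/2-1$, which matches our choice of $\nu$.

For $c\in\C$, let $\alpha_c$ be the color $m\mapsto\frac12\ell m(m+1)z+cm\iota$, and let $w(c)=G_{\alpha_c}(e^{cP})$. By \eqref{shift} and \eqref{hyper}, inserting $e^{cP}$ with color $\alpha_c$ is the same as inserting $F^*e^{cP_Y}$ with the color for $c=0$. Theorem \ref{tqft} and Lemma \ref{mckay} therefore give
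\begin{equation}\label{residue}
\varepsilon\big(w(c_1)\star\dots\star w(c_4)\big)=\sum_{d\ge0}Q^d\Res_{x=0}\,e^{(c_1+\dots+c_4)x}\varphi_z(x)^{\ell(d+1)}dx .
\end{equation}

The elements $w(c)$ are congruent to $e^{cP}$ modulo $Q$, so they are invertible and span $H$. Hence \eqref{residue} implies $w(c_1)\star w(c_2)=w(c_1+c_2)\star w(0)$. In each degree in $Q$, the function $w(c)$ is polynomial in $c$. It follows that $w(c)=w(0)\star\exp_\star(c\xi)$ for some $\xi$ congruent to $P$ modulo $Q$.

The element $\xi$ is topologically nilpotent and generates $H$. Expanding \eqref{residue} in powers of $c_1$, we get for every $f\in\C[[x,Q]]$
\[
\varepsilon\big(w(0)^{\star4}\star f(\xi)\big)=\sum_{d\ge0}Q^d\Res_{x=0}f(x)\varphi_z(x)^{\ell(d+1)}dx .
\]
For $f=x^k(\varphi_z^{-\ell}-Q)$ with $k\geq0$, the sum telescopes to $\Res x^kdx=0$. By nondegeneracy, $\varphi_z(\xi)^{-\ell}=Q$. This gives a surjection from the stated ring onto $H$. Both are free of rank $\ell$ over $\C[[Q]]$, so it is an isomorphism.
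\end{proof}

\section{Proof of Theorem \ref{split}}

\subsection{Degenerating the domain}

We treat the two formulas together. Let $C_0$ be a stable curve with one node. Let $C'$ be its normalization, with new markings labelled $-$ and $+$. If $C'$ is disconnected, we take $M(C',\beta)$ to be the disjoint union, over the splittings of $\beta$, of the products of the spaces for its two components.

Choose a family of stable curves over a smooth connected curve $B$, with fiber $C_0$ over $0\in B$. We require that the other fibers be smooth, and that the node be smoothed to first order. Let $M_B\to\fM$ be the corresponding families of spaces of stable maps and of labelled domains. Let $M_0$ be the fiber of $M_B$ over $0$.

A domain lying over $0$ contains a chain of $r\ge0$ rational curves in place of the node. Call the $r+1$ nodes along it the \emph{chain nodes}, and number them from the $-$ side to the $+$ side. A local coordinate on $B$ pulls back to the product of their smoothing parameters. So $\fM$ is smooth, and its fiber over $0$ is a normal crossings divisor. The normalization $b:\fD\to\fM$ of this divisor classifies domains with one chosen chain node. Cutting at that node gives
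\[
\fD=\fM(C',\beta),\qquad D:=M_B\times_{\fM}\fD=M(C',\beta)\times_{X\times X}X .
\]
The second equality holds for derived stacks, since a map from a glued curve is a map from the cut curve that agrees at the two new markings (see \cite{MR}). The other chain nodes become the nodes of types $(\pm,\gamma)$. On $I\fD$ put
\[
\Pi=\prod_\gamma\Ell_{-\lambda(\gamma)}(R_{-,\gamma})\,\Ell_{\lambda(\gamma)}(R_{+,\gamma}).
\]

\begin{lem}\label{key}
$[IM_0]^{\vir}=b_*\big(\Pi\cap[ID]^{\vir}\big)$.
\end{lem}

We first deduce the theorem. The complexes $R_{i,\gamma}$ with $0\le i\le n$ are defined on all of $\fM$. Let $L$ be the normal bundle of $b$, and put
\[
\Theta_B=\Ell_z\Big(T_{M_B}-b_*L-\sum_{i,\gamma}R_{i,\gamma}\Big)\prod_{i,\gamma}\Ell_{\alpha_i(\gamma)}(R_{i,\gamma}).
\]
Over a point of $B$ other than $0$, this restricts to $\Theta$. So the left side of Theorem \ref{split} is computed by integrating $\Theta_B\prod\ev_i^*u_i$ over $[IM_0]^{\vir}$.

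On $D$ we have the following identities in $K$-theory:
\[
b^*T_{M_B}=T_{M(C',\beta)}-\ev_+^*TX+L,\qquad b^*b_*L=L-\OO+\sum_\gamma(R_{-,\gamma}+R_{+,\gamma}).
\]
In the second, $L-\OO$ comes from the chosen branch, and the sum comes from the branches transverse to it. By transversality, each $R_{i,\gamma}$ restricts to the complex of the same name for $C'$. Hence $\Pi\cdot b^*\Theta_B$ is the class \eqref{theta} for $C'$, with colors $-\lambda$ and $\lambda$ at the new markings, divided by $\ev_+^*\Ell_z(TX)$.

Finally, $ID$ is the pullback of the diagonal of $X$ to $IM(C',\beta)$. The pushforward of $\Ell_z(TX)^{-1}$ along the diagonal is $\sum v_k\otimes v_k'$. So Lemma \ref{key} gives the right side of Theorem \ref{split}.

\subsection{Contributions of chains}

It remains to prove Lemma \ref{key}. Fix an $N$ that works for $M_B$, and form $I\fM=\Map(B\Gamma,\fM)$. This is an Artin stack \cite{HR}. It is smooth, and the $\Gamma$-fixed loci in equivariant versal deformations give its local models.

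Automorphisms over $B$ fix each chain node, so $\Gamma$ acts on the $k$th smoothing line $L_k$ by a character $t_k$. The tensor product of these lines comes from $B$, so $\sum t_k=0$. On $I\fM$, the smoothing parameters with $t_k=0$ are part of a local coordinate system, and the others vanish identically.

Let $\mathbf x$ be the pullback to $I\fM$ of the class of the point $0\in B$, in cohomology with supports in the fiber over $0$. We will show that
\begin{equation}\label{goal}
b_*\Pi=\mathbf x
\end{equation}
in that group. Capping with $[IM_B]^{\vir}$ then gives the lemma, by base change.

A \emph{chain} $\mathsf c$ is either empty, or a sequence $t_0,\gamma_1,t_1,\dots,\gamma_r,t_r$ of characters and nonzero effective classes with $\sum t_k=0$. Call a subset $J\subset\{0,\dots,r\}$ \emph{admissible} if it contains every $k$ with $t_k\ne0$. It determines a chain $\mathsf c_J$: keep the $t_k$ with $k\in J$, add up the classes between consecutive ones, and drop the classes at the two ends.

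Let $\fD_{\mathsf c}$ be the smooth stack of points of $I\fM$ with $r+1$ chosen chain nodes, subject to three conditions:
\begin{itemize}
\item the characters of the chosen nodes are $t_0,\dots,t_r$;
\item the parts of the curve between consecutive chosen nodes have degrees $\gamma_1,\dots,\gamma_r$;
\item every other chain node has trivial character.
\end{itemize}
For the empty chain, no node is chosen and only the last condition applies. Write $b_{\mathsf c}:\fD_{\mathsf c}\to I\fM$ for the projection, and $x_k=c_1(L_k)$ for the classes of the chosen nodes. Only finitely many $\fD_{\mathsf c}$ are nonempty.

To a family $f$ of power series $f_{\mathsf c}\in\C[[x_0,\dots,x_r]]$ we attach a class and a family of Laurent series:
\[
\{f\}=\sum_{\mathsf c}b_{\mathsf c*}f_{\mathsf c},\qquad (\Sigma f)_{\mathsf c}=\sum_{J\text{ admissible}}\frac{f_{\mathsf c_J}\big((x_k)_{k\in J}\big)}{\prod_{k\notin J}x_k}.
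\]
If $f_\emptyset=0$, we take $\{f\}$ with supports in the fiber over $0$. Call a family $F$ of Laurent series \emph{compatible} if each $F_{\mathsf c}\prod_{t_k=0}x_k$ is a power series, and
\[
\Res_{x_k=0}F_{\mathsf c}=F_{\mathsf c\setminus k}\quad\text{whenever }t_k=0 .
\]
Here $\mathsf c\setminus k$ is the chain $\mathsf c_J$ for the complement $J$ of $k$.

\begin{lem}\label{strata}
\textup{(a)} The map $\Sigma$ is a bijection from families of power series to compatible families.

\textup{(b)} If $(\Sigma f)_{\mathsf c}=(\sum_kx_k)\,(\Sigma f')_{\mathsf c}$ for every $\mathsf c$, then $\{f\}=f'_\emptyset\,\mathbf x$.
\end{lem}

\begin{proof}
(a) The residue of $(\Sigma f)_{\mathsf c}$ at $x_k=0$ selects the terms with $k\notin J$, so $\Sigma f$ is compatible. Conversely, given a compatible $F$, solve $\Sigma f=F$ by induction on the length of $\mathsf c$. Then $f_{\mathsf c}$ must be $F_{\mathsf c}$ minus the terms for the proper subsets $J$. Its residues vanish by induction, so it is a power series.

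(b) By linearity, assume that $f'$ is nonzero for only one chain $\mathsf c$. In each term of $(\sum x_k)\,\Sigma f'$, separate the variables indexed by $J$ from the others. A variable $x_l$ with $l\notin J$ cancels a denominator, and so has the effect of adding $l$ to $J$. By the uniqueness in (a), the family $f$ therefore has two parts. One is $(\sum x_k)f'_{\mathsf c}$ on $\mathsf c$. The other is a copy of $f'_{\mathsf c}$ for each way of adding to $\mathsf c$ one node with trivial character.

The stacks for these longer chains together form the normalization of the divisor $\partial\subset\fD_{\mathsf c}$ of curves with a further chain node. Hence
\[
\{f\}=b_{\mathsf c*}\Big(f'_{\mathsf c}\cdot\big(\textstyle\sum_kx_k+[\partial]\big)\Big).
\]
If $\mathsf c$ is nonempty, then $\sum x_k+[\partial]$ is the first Chern class of the pullback of $\OO_B(0)$. It vanishes because $\fD_{\mathsf c}$ lies over $0$. If $\mathsf c$ is empty, then $[\partial]$ is the restriction of $\mathbf x$ to $\fD_\emptyset$. The other components of $I\fM$ lie over $0$, so $\mathbf x$ vanishes on them.
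\end{proof}

We can now prove \eqref{goal}. Put $\psi_a(t;x)=\Phi_a(t;x)-\delta_t/x$, which is a power series. Let $\fD'$ be one of the smooth divisors $\fD_{\pm,\gamma}\subset\fD$. On a component of $I\fD$ where $\OO(\fD')$ has character $t$ and Chern class $x$, the class $[I\fD']$ equals $x$ if $t=0$, and equals $1$ otherwise. In both cases
\[
\Ell_a(\OO(\fD'))=\delta_t+[I\fD']\,\psi_a(t;x).
\]

Substitute this into $\Pi$ and expand. The divisors meet transversally. Each term chooses some chain nodes in addition to the one at which we cut, and the factors $\delta_t$ force the remaining chain nodes to have trivial character. Put $a_k=\lambda(\gamma_1+\dots+\gamma_k)$. If the cut is at the $j$th chosen node, then the $k$th has weight $a_k-a_j$, on either side of the cut. This is where the linearity of $\lambda$ is used. We obtain $b_*\Pi=\{f\}$, where $f_\emptyset=0$ and
\[
f_{\mathsf c}=\sum_{j}\prod_{k\ne j}\psi_{a_k-a_j}(t_k;x_k),\qquad\text{so that}\qquad(\Sigma f)_{\mathsf c}=\sum_j\prod_{k\ne j}\Phi_{a_k-a_j}(t_k;x_k).
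\]

Define $F_\emptyset=1$, and $F_{\mathsf c}=(\Sigma f)_{\mathsf c}/(x_0+\dots+x_r)$ for nonempty $\mathsf c$. For $r\ge1$, Lemma \ref{fay} shows that the division creates no new pole, and the residue conditions are inherited from $\Sigma f$. For $r=0$ we have $F_{\mathsf c}=1/x_0$, whose residue is $F_\emptyset$. So $F$ is compatible. By Lemma \ref{strata}(a), $F=\Sigma f'$ with $f'_\emptyset=1$. By Lemma \ref{strata}(b), $\{f\}=\mathbf x$. This proves \eqref{goal}, and with it Lemma \ref{key} and Theorem \ref{split}.\qed

\begin{thebibliography}{99}
\bibitem{AB} M. Abouzaid and S. Bai, \emph{Bordism and resolution of singularities, with applications to Gromov--Witten theory}, preprint, 2024.
\bibitem{AMS} M. Abouzaid, M. McLean and I. Smith, \emph{Gromov--Witten invariants in complex and Morava-local $K$-theories}, Geom. Funct. Anal. 34 (2024).
\bibitem{AO} M. Aganagic and A. Okounkov, \emph{Elliptic stable envelopes}, J. Amer. Math. Soc. 34 (2021).
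\bibitem{AFG} M. Ando, C. French and N. Ganter, \emph{The Jacobi orientation and the two-variable elliptic genus}, Algebr. Geom. Topol. 8 (2008).
\bibitem{BR} D. Bergh and D. Rydh, \emph{Functorial destackification and weak factorization of orbifolds}, arXiv:1905.00872.
\bibitem{BL} L. Borisov and A. Libgober, \emph{McKay correspondence for elliptic genera}, Ann. of Math. 161 (2005).
\bibitem{BHL} E. Bouaziz, I. Huq-Kuruvilla and Y.-P. Lee, \emph{A framework for quantum generalized cohomology. Part I. The quantum product}, arXiv:2612.32100.
\bibitem{CSZ} Z. Cao, E. Sharpe and H. Zhang, \emph{Towards quantum elliptic cohomology from GLSMs}, arXiv:2609.09277.
\bibitem{CG} T. Coates and A. Givental, \emph{Quantum cobordisms and formal group laws}, in The Unity of Mathematics, Progr. Math. 244, 2006.
\bibitem{Co} K. Costello, \emph{Higher genus Gromov--Witten invariants as genus zero invariants of symmetric products}, Ann. of Math. 164 (2006).
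\bibitem{DLM} C. Dong, K. Liu and X. Ma, \emph{On orbifold elliptic genus}, in Orbifolds in Mathematics and Physics, Contemp. Math. 310, 2002.
\bibitem{Gi1} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Int. Math. Res. Not. (1996).
\bibitem{Gi2} A. Givental, \emph{On the WDVV equation in quantum $K$-theory}, Michigan Math. J. 48 (2000).
\bibitem{HR} J. Hall and D. Rydh, \emph{Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory 13 (2019).
\bibitem{HLP} D. Halpern-Leistner and A. Preygel, \emph{Mapping stacks and categorical notions of properness}, Compos. Math. 159 (2023).
\bibitem{HK} I. Huq-Kuruvilla, \emph{Multiplicative quantum cobordism theory}, arXiv preprint, 2021.
\bibitem{Kh} A. Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.
\bibitem{Lee} Y.-P. Lee, \emph{Quantum $K$-theory I: Foundations}, Duke Math. J. 121 (2004).
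\bibitem{MR} E. Mann and M. Robalo, \emph{Brane actions, categorifications of Gromov--Witten theory and quantum $K$-theory}, Geom. Topol. 22 (2018).
\bibitem{NS} N. Nekrasov and S. Shatashvili, \emph{Supersymmetric vacua and Bethe ansatz}, Nuclear Phys. B Proc. Suppl. 192--193 (2009).
\bibitem{Po} A. Polishchuk, \emph{Classical Yang--Baxter equation and the $A_\infty$-constraint}, Adv. Math. 168 (2002).
\bibitem{RS} C. Ravi and B. Sreedhar, \emph{Virtual equivariant Grothendieck--Riemann--Roch formula}, Doc. Math. 26 (2021).
\bibitem{RW} R. Rim\'anyi and A. Weber, \emph{Elliptic classes of Schubert varieties via Bott--Samelson resolution}, J. Topol. 13 (2020).
\bibitem{STV} T. Sch\"urg, B. To\"en and G. Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).
\bibitem{Toe} B. To\"en, \emph{Th\'eor\`emes de Riemann--Roch pour les champs de Deligne--Mumford}, $K$-Theory 18 (1999).
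\bibitem{Ton} V. Tonita, \emph{A virtual Kawasaki--Riemann--Roch formula}, Pacific J. Math. 268 (2014).
\bibitem{Tot} B. Totaro, \emph{Chern numbers for singular varieties and elliptic homology}, Ann. of Math. 151 (2000).
\end{thebibliography}
\end{document}
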